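\documentclass[reqno,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,booktabs,enumitem}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\setlist[enumerate]{label=\textup{(\roman*)},leftmargin=*}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\T}{\mathbb T}
\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Newt}{Newt}

\title{The Zaks--Perles--Wills volume conjecture in all dimensions}
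\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that a lattice polytope of dimension $d\ge4$ with $k\ge1$ interior lattice points has volume at most $(k+1)(s_d-1)^2/d!$, where $s_d$ is the $d$th Sylvester number, and that the Zaks--Perles--Wills simplex is the only extremal polytope. Since dimension three is known, the Zaks--Perles--Wills volume conjecture follows in full. The main tool is a sharp bound for the covering radius of a convex body in terms of the volumes of its lattice projections. It also proves the subspace flatness conjecture and gives a linear bound for the flatness constant.
\end{abstract}

\section{Introduction}

Throughout, a \emph{lattice polytope} is a full-dimensional polytope in $\R^d$ with vertices in $\Z^d$, and a \emph{convex body} is a full-dimensional compact convex set. For a convex body $K\subset\R^d$ of Euclidean volume $\vol(K)$, put
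\[
I(K)=|\Int(K)\cap\Z^d|,\qquad \Vol(K)=d!\vol(K).
\]
The normalized volume $\Vol(P)$ of a lattice polytope is an integer. We write $P\simeq Q$ when an affine automorphism of $\Z^d$ carries $P$ to $Q$.

Hensley \cite{Hen} showed that the volume of a lattice polytope with $I(P)=k\ge1$ is bounded in terms of $d$ and $k$. His estimate was improved by Lagarias and Ziegler \cite{LZ} and by Pikhurko \cite{Pik}, who obtained $\vol(P)\le(8d)^d15^{d2^{2d+1}}k$.

The largest known examples come from the \emph{Sylvester sequence} $2,3,7,43,1807,\ldots$. We define it together with its partial products by
\[
N_0=1,\qquad s_{j+1}=N_j+1,\qquad N_{j+1}=N_js_{j+1}\qquad(j\ge0).
\]
Thus $(N_j)_{j\ge0}=(1,2,6,42,1806,3263442,\ldots)$. The $s_i$ are pairwise coprime, and
\begin{equation}\label{eq:sylvester}
\frac1{s_1}+\cdots+\frac1{s_j}=1-\frac1{N_j}.
\end{equation}
The simplex of Zaks, Perles, and Wills \cite{ZPW} is
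\[
S_{d,k}=\conv\bigl(0,s_1e_1,\ldots,s_{d-1}e_{d-1},(k+1)N_{d-1}e_d\bigr).
\]
It has $k$ interior lattice points and normalized volume $(k+1)N_{d-1}^2=(k+1)(s_d-1)^2$. We state the associated conjecture in the form of \cite[Conjecture~1.5]{BK}.

\begin{conjecture}\label{conj}
Let $d\ge3$ and $k\ge1$. If $P\subset\R^d$ is a lattice polytope with $I(P)=k$, then $\vol(P)\le\vol(S_{d,k})$. Unless $(d,k)=(3,1)$, equality forces $P\simeq S_{d,k}$.
\end{conjecture}

Averkov, Kr\"umpelmann, and Nill proved this for simplices with $k=1$ \cite{AKN15}, and up to a factor linear in $d$ for all simplices \cite{AKN20}. Balletti, Kasprzyk, and Nill \cite{BKN} proved it for reflexive polytopes. In dimension three, the cases $k=1$ and $k=2$ follow from the classifications in \cite{Kas} and \cite{BK}. Liu, Tang, Tao, and Zhang \cite{LTTZ} recently settled dimension three for all $k\ge3$, and they report there a proof for simplices of every dimension. We treat arbitrary lattice polytopes in all remaining dimensions.

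\begin{theorem}\label{main}
Let $d\ge4$, and let $P\subset\R^d$ be a lattice polytope with $k=I(P)\ge1$. Then
\[
\vol(P)\le\frac{(k+1)(s_d-1)^2}{d!},
\]
with equality if and only if $P\simeq S_{d,k}$.
\end{theorem}

Combined with \cite{Kas,BK,LTTZ}, this proves Conjecture~\ref{conj}.

The proof in \cite{LTTZ} is organized by lattice width, which is the least volume of a one-dimensional lattice projection. We use projections of every dimension. Take the largest $j<d$ such that $P$ projects onto a $j$-dimensional lattice polytope of normalized volume at most $N_j$. The volume of $P$ is then controlled by a single fiber. If $j=d-1$, the fiber is a segment, and we obtain the bound and its equality case directly. If $j<d-1$, all projections of the fiber are large, and we must deduce that it contains many lattice points.

This deduction rests on a new inequality for the covering radius, Theorem~\ref{covering}. As a by-product, we prove the subspace flatness conjecture, which originates with Kannan and Lov\'asz \cite{KL}, with the optimal factor $1+\frac12+\cdots+\frac1n$. We also show that the flatness constant in dimension $n$ is $O(n)$. The best earlier bounds we know of are $O(\log^{3/2}n)$ and $O(n\sqrt{\log n})$, respectively, due to Letwin, Reis, and Rothvoss \cite{LRR} after work of Reis and Rothvoss \cite{RR}. The inequality is proved by cutting down log canonical centers on a complex torus, a method borrowed from work on Fujita's freeness conjecture \cite{AS,Hel,Kaw}.

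Section~\ref{sec:fibers} compares a polytope with its fibers, and Section~\ref{sec:equality} handles $j=d-1$. Section~\ref{sec:covering} states the covering inequality and turns it into volume bounds. These are applied in Section~\ref{sec:strict}, which ends with the proof of Theorem~\ref{main}. Appendix~\ref{app:covering} proves the covering inequality, and Appendix~\ref{app:small} treats four cases in dimensions four and five.

\section{Volume bounds from a single fiber}\label{sec:fibers}

A \emph{lattice projection of rank $i$} is a linear map $\varphi:\R^n\to\R^i$ with $\varphi(\Z^n)=\Z^i$. For a convex body $K\subset\R^n$, set $V_0(K)=1$ and
\[
V_i(K)=\inf\{\Vol(\varphi K):\varphi\text{ is a lattice projection of rank }i\}\qquad(1\le i\le n).
\]
So $V_1(K)$ is the lattice width and $V_n(K)=\Vol(K)$. For a lattice polytope, each $V_i$ is an integer and the infimum is attained. We call $K$ \emph{hollow} if $I(K)=0$.

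For a convex body $L\subset\R^j\times\R^m$, write $L_x=\{z:(x,z)\in L\}$ for its \emph{fiber} over $x$. If $x$ is interior to the image of $L$ in $\R^j$, then $\Int(L_x)$ is the fiber of $\Int(L)$. For a facet $F$ of a lattice polytope $Q$, let $h_F$ be the lattice distance from $F$: the primitive integral affine function that vanishes on $F$ and is nonnegative on $Q$.

For $Q=[0,2]$ and $m=2$, the following inequality is that of \cite[Lemma~3.2]{LTTZ}.

\begin{lemma}\label{fiber}
Let $j,m\ge1$, and let $L\subset\R^j\times\R^m$ be a convex body whose image $Q$ in $\R^j$ is a lattice polytope. For every $p\in\Int(Q)\cap\Z^j$,
\[
\Vol(L)\le\Vol(Q)^{m+1}\Vol(L_p).
\]
If $m=1$ and equality holds, then $x\mapsto\vol(L_x)/\vol(L_p)$ is a convex combination of functions $h_F$, and for each facet $F$ that occurs, $h_F(p)=1$ and $Q$ is a simplex of lattice height $\Vol(Q)$ over $F$.
\end{lemma}

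\begin{proof}
Put $V=\Vol(Q)$. We first show that every facet $F$ satisfies
\begin{equation}\label{eq:moment}
\int_Qh_F^m\le\frac{m!}{(j+m)!}V^{m+1}.
\end{equation}
For $j=1$ this is an equality, so let $j\ge2$. Let $a(t)$ be the normalized volume of $Q\cap\{h_F=t\}$ with respect to the lattice parallel to $F$. Put $b(t)=\max\{1-t/V,0\}^{j-1}$. Both functions have integral $V/j$ over $[0,\infty)$. Since $F$ has lattice vertices, $a(0)\ge1$. If $H=\max_Qh_F$, then $Q$ contains a pyramid over $F$ of normalized volume $a(0)H$, so $H\le V$.

By the Brunn--Minkowski inequality, $a(t)^{1/(j-1)}-(1-t/V)$ is concave on $[0,H]$, and it is nonnegative at $0$. Hence there is $t_0\ge0$ with $a\ge b$ on $[0,t_0]$ and $a\le b$ on $(t_0,\infty)$. Therefore
\[
\int_0^\infty t^m(a-b)\,dt=\int_0^\infty(t^m-t_0^m)(a-b)\,dt\le0.
\]
Evaluating $\int t^mb\,dt$ and dividing by $(j-1)!$ gives \eqref{eq:moment}. Equality requires $a=b$, and so $a(0)=1$ and $H=V$. In that case $F$ is a unimodular simplex and $Q$ equals the pyramid above.

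The function $g(x)=(\vol(L_x)/\vol(L_p))^{1/m}$ is concave on $Q$. Choose an affine function $\ell\ge g$ with $\ell(p)=1$. As $\ell\ge0$ on $Q$, Farkas' lemma gives
\[
\ell=\sum_F\lambda_F\frac{h_F}{h_F(p)},\qquad\lambda_F\ge0,\qquad\sum_F\lambda_F=1.
\]
Each $h_F(p)$ is a positive integer. By convexity of $t^m$,
\[
\frac{\vol(L)}{\vol(L_p)}=\int_Qg^m\le\int_Q\ell^m\le\sum_F\lambda_F\int_Qh_F^m,
\]
and \eqref{eq:moment} yields the inequality. If $m=1$ and equality holds, then $g=\ell$, and every $F$ with $\lambda_F>0$ has $h_F(p)=1$ and attains equality in \eqref{eq:moment}.
\end{proof}

We now fix the notation for the rest of the proof. Let $P\subset\R^d$ be a lattice polytope none of whose lattice projections of rank $1,\ldots,d-1$ is hollow. This holds whenever $I(P)\ge1$. Put
\begin{equation}\label{eq:setup}
j=\max\{0\le i<d:V_i(P)\le N_i\},\qquad n=d-j,\qquad N=N_j,\qquad u=\frac{N_{d-1}^2}{N^{n+1}}.
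\end{equation}
If $j\ge1$, choose lattice coordinates in which the image $Q$ of $P\subset\R^j\times\R^n$ in $\R^j$ has $\Vol(Q)\le N$. Take any $p\in\Int(Q)\cap\Z^j$ and set $K=P_p$. If $j=0$, set $K=P$.

\begin{proposition}\label{reduction}
We have $I(K)\le I(P)$ and $\Vol(P)\le N^{n+1}\Vol(K)$. Moreover,
\begin{equation}\label{eq:lower}
V_i(K)\ge\frac{s_{j+i+1}}{N^{i+1}}>\frac{N_{j+i}}{N^{i+1}}\qquad(1\le i<n).
\end{equation}
\end{proposition}

\begin{proof}
By maximality of $j$ and integrality, $V_{j+i}(P)\ge N_{j+i}+1=s_{j+i+1}$ for $1\le i<n$. This settles $j=0$. For $j\ge1$, the first claim is clear and the second follows from Lemma~\ref{fiber}. Let $\varphi:\R^n\to\R^i$ be a lattice projection. The polytope $(\mathrm{id}\times\varphi)P$ lies over $Q$ and has fiber $\varphi K$ over $p$. Lemma~\ref{fiber} gives $V_{j+i}(P)\le N^{i+1}\Vol(\varphi K)$.
\end{proof}

For planar fibers we use the area bounds of Averkov and Wagner \cite{AW} and Bohnert \cite{Boh}, as collected in \cite[Proposition~2.3]{LTTZ}. For a planar convex body $L$ of lattice width $w$, they bound $\Vol(L)/(I(L)+1)$ by $w^2/(w-1)$ if $1<w\le2$, and by $9/2$ if $w\ge2$. The first expression decreases on $(1,2]$ and equals $9/2$ at $w=3/2$. Hence
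\begin{equation}\label{eq:planar}
\Vol(L)\le\frac{v^2}{v-1}\bigl(I(L)+1\bigr)\qquad\text{whenever }1<v\le\tfrac32\text{ and }V_1(L)\ge v.
\end{equation}

\section{One-dimensional fibers and the equality case}\label{sec:equality}

When $n=1$, the length of the fiber is bounded by its number of interior lattice points plus one. To identify the extremal polytopes we use the following result \cite[Theorem~2.1]{AKN15}. If a lattice simplex of dimension $j$ has a unique interior lattice point, then all barycentric coordinates of that point are at least $1/N_j$. This value occurs only for simplices equivalent to $\conv(0,s_1e_1,\ldots,s_je_j)$.

\begin{theorem}\label{equality}
Let $d\ge4$ and $k=I(P)\ge1$, and suppose that $n=1$ in \eqref{eq:setup}. Then $\Vol(P)\le(k+1)N_{d-1}^2$, and equality implies $P\simeq S_{d,k}$.
\end{theorem}

\begin{proof}
Here $N=N_{d-1}$. For every $p\in\Int(Q)\cap\Z^{d-1}$, Lemma~\ref{fiber} gives
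\[
\Vol(P)\le\Vol(Q)^2\vol(P_p)\le N^2\bigl(I(P_p)+1\bigr)\le N^2(k+1).
\]

Suppose that equality holds throughout. Then $I(P_p)=k\ge1$ for every such $p$, so $p$ is unique. Also $\Vol(Q)=N$. The segment $P_p$ has length $k+1$ and only $k$ interior lattice points, so its endpoints are integers. By the equality statement of Lemma~\ref{fiber}, $Q$ is a simplex in which $p$ has a barycentric coordinate $1/N$. We may therefore assume that
\[
Q=\conv(0,s_1e_1,\ldots,s_{d-1}e_{d-1}),\qquad p=(1,\ldots,1).
\]
The coordinate of $p$ at the vertex $s_ie_i$ is $1/s_i\ne1/N$. Thus the only facet that can occur in Lemma~\ref{fiber} is the facet $F$ opposite to $0$, and $\vol(P_x)=(k+1)h_F(x)$.

The upper boundary of $P$ is the graph of a concave function on $Q$, and the lower boundary is the graph of a convex function $l$. Their difference is affine, so $l$ is affine. It takes integer values at the vertices of $Q$, whence $l(x)=l(0)+\sum_im_ix_i/s_i$ with $l(0),m_i\in\Z$. Since $l(p)\in\Z$ and the $s_i$ are pairwise coprime, $s_i$ divides $m_i$. The map $(x,z)\mapsto(x,z-l(x))$ is therefore unimodular. It carries $P$ to
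\[
\{(x,z):x\in Q,\ 0\le z\le(k+1)h_F(x)\}=S_{d,k}.\qedhere
\]
\end{proof}

\section{Volume bounds from the covering radius}\label{sec:covering}

For $n\ge2$ we need to convert the lower bounds \eqref{eq:lower} into lattice points. We first state the inequality that produces one point in every translate of a body, and then use it to produce many.

\subsection{A sharp covering inequality}

The \emph{covering radius} of a convex body $K\subset\R^n$ is $\mu(K)=\min\{t>0:tK+\Z^n=\R^n\}$. If $\mu(K)<1$, then no translate of $K$ is hollow.

As a model, take $y_1\ge\cdots\ge y_n>0$ and $K=\conv(0,e_1/y_1,\ldots,e_n/y_n)$. A lattice projection of rank $i$ has a nonzero integer $i\times i$ minor, so $V_i(K)=1/(y_1\cdots y_i)$. The dilate $(y_1+\cdots+y_n)K$ is hollow, so $\mu(K)\ge y_1+\cdots+y_n$. These simplices attain equality in the next theorem, which is proved in Appendix~\ref{app:covering}. In the plane, bounds of this kind are due to Averkov and Wagner \cite{AW}.

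\begin{theorem}\label{covering}
Let $K\subset\R^n$ be a convex body, and let $y_1,\ldots,y_n>0$ satisfy $V_i(K)\,y_1\cdots y_i\ge1$ for $1\le i\le n$. Then
\[
\mu(K)\le y_1+\cdots+y_n.
\]
\end{theorem}

We record two consequences that are not needed for Theorem~\ref{main}. Let $\mu_{\mathrm{KL}}(K)$ be the supremum of $\vol(\varphi K)^{-1/i}$ over all $i\ge1$ and all lattice projections $\varphi$ of rank $i$.

\begin{corollary}\label{flatness}
Every convex body $K\subset\R^n$ satisfies $\mu(K)\le(1+\frac12+\cdots+\frac1n)\mu_{\mathrm{KL}}(K)$, and the factor is optimal. If $K$ is hollow, its lattice width is at most $8n/\pi$.
\end{corollary}

\begin{proof}
For the first claim take $y_i=\mu_{\mathrm{KL}}(K)/i$. The model simplex with $y_i=1/i$ attains equality.

Now let $w=V_1(K)$, and let $L$ be the image of $K$ under a lattice projection of rank $i$. Its lattice width is at least $w$, so Minkowski's theorem gives $w^i\vol((L-L)^\circ)\le2^i$. Kuperberg's inequality \cite{Kup} gives $\vol(L-L)\vol((L-L)^\circ)\ge\pi^i/i!$, and the Rogers--Shephard inequality gives $\vol(L-L)\le4^i\vol(L)$. Hence $V_i(K)\ge(\pi w/8)^i$. For hollow $K$ we obtain $1\le\mu(K)\le8n/(\pi w)$.
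\end{proof}

\begin{remark}
The symmetric Mahler inequality, proved in the preprint \cite{OAIM}, replaces $\pi$ by $4$ here. The resulting bound $2n$ is asymptotically sharp, since there are hollow simplices of width $2n-o(n)$ \cite{MSW}.
\end{remark}

Nill and Ziegler \cite{NZ} bounded the volume of hollow lattice polytopes that have no hollow projection. The following bound is sharp, because $S_{d,0}$ belongs to this class (see \cite[Section~2]{AKN15}).

\begin{corollary}
Let $d\ge2$, and let $P\subset\R^d$ be a hollow lattice polytope with no hollow lattice projection of rank $d-1$. Then $\Vol(P)\le(s_d-1)^2$.
\end{corollary}

\begin{proof}
Projections of lower rank factor through rank $d-1$, so Proposition~\ref{reduction} applies, and $K$ is hollow. Take $y_i=N/s_{j+i}$ for $i<n$, so that $y_1\cdots y_i=N^{i+1}/N_{j+i}$, and take $y_n=N_{d-1}/(N^n\Vol(K))$. Theorem~\ref{covering} and \eqref{eq:sylvester} give $1\le1-N/N_{d-1}+y_n$. Hence $\Vol(K)\le u$ and $\Vol(P)\le N_{d-1}^2$.
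\end{proof}

\subsection{Counting interior lattice points}

Let $K\subset\R^n$ be any convex body, with $n\ge2$. For positive $y=(y_1,\ldots,y_{n-1})$, put
\[
\tau=1-(y_1+\cdots+y_{n-1}),\qquad Y=(y_1\cdots y_{n-1})^{-1}.
\]
We call $y$ \emph{admissible} for $K$ if $\tau>0$ and $V_i(K)\,y_1\cdots y_i\ge1$ for $1\le i<n$. The proof of the second estimate below adapts to fibers the inequality $I(K)\ge(1-\mu(K))^n\vol(K)$ of Freyer and Lucas \cite{FL}.

\begin{proposition}\label{count}
Let $y$ be admissible for $K$, and let $r\ge2$ be an integer with $I(K)<r$. Then
\begin{align}
\frac{\Vol(K)}r&\le\max\left\{\frac{nV_{n-1}(K)}{\min_ly_l},\ \frac Y\tau\right\},\label{eq:chord}\\
\frac{\Vol(K)}r&\le\max\left\{\frac{n!\,V_i(K)}{i!\,\tau^{n-i}},\ \frac{(n-i)Y}\tau\right\}\qquad(0\le i<n).\label{eq:section}
\end{align}
\end{proposition}

\begin{proof}
Suppose that \eqref{eq:chord} fails. Then some lattice projection $\varphi$ of rank $n-1$ satisfies $\vol(K)/\vol(\varphi K)>r/\min_ly_l$. Choose coordinates with $\ker\varphi=\R e_n$, and let $K'$ be obtained from $K$ by dividing the last coordinate by $r$. Then $K'$ contains a segment parallel to $e_n$ of length $\ell>1/\min_ly_l$.

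We claim that $y$ is admissible for $K'$. Let $\psi$ be a lattice projection of rank $i<n$. If $\psi(e_n)=0$, then $\psi K'=\psi K$. Otherwise, let $\sigma:\R^i\to\R^{i-1}$ be a lattice projection with kernel $\R\psi(e_n)$, so that $\sigma\psi K'=\sigma\psi K$. The lattice length of the fibers of $\psi K'$ under $\sigma$ is a nonnegative concave function with maximum at least $\ell$. Comparison with a cone gives
\[
\Vol(\psi K')\ge\ell\,V_{i-1}(K)\ge(y_1\cdots y_i)^{-1},
\]
which proves the claim. Since $\Vol(K')>Y/\tau$, Theorem~\ref{covering} applies to $K'$ with some $y_n<\tau$, and $\mu(K')<1$. Thus $\Int(K)$ meets all $r$ cosets of $\Z^{n-1}\times r\Z$ in $\Z^n$, contrary to $I(K)<r$.

For \eqref{eq:section}, put $m=n-i$ and assume that $\Vol(K)/r>mY/\tau$. Theorem~\ref{covering} applies with some $y_n<\tau/(mr)$. Hence $\mu(K)<1-\theta$, where $\theta=\tau(1-\frac1{mr})$. Let $\varphi$ be a lattice projection of rank $i$; for $i=0$, read $\vol(\varphi K)=1$. In lattice coordinates adapted to $\varphi$, some fiber of $\theta K$ has $m$-dimensional volume at least $\theta^m\vol(K)/\vol(\varphi K)$. By averaging over translations, some translate $\theta K+z$ contains at least this many lattice points. Adding to them a fixed interior lattice point of $(1-\theta)K-z$ gives distinct interior lattice points of $K$. By Bernoulli's inequality,
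\[
r-1\ge\theta^m\frac{\vol(K)}{\vol(\varphi K)}\ge\tau^m\,\frac{r-1}r\,\frac{\vol(K)}{\vol(\varphi K)}.
\]
Now cancel $r-1$ and take the infimum of $\vol(\varphi K)$.
\end{proof}

\section{Strict volume bounds for larger fibers}\label{sec:strict}

We return to the notation \eqref{eq:setup}, with $d\ge4$, $k=I(P)\ge1$, and $n\ge2$. Put $r=k+1$. By Proposition~\ref{reduction}, the strict form of the volume bound will follow from
\begin{equation}\label{eq:goal}
\Vol(K)/r<u.
\end{equation}
We prove this here except for four pairs $(j,n)$. It is convenient to set
\[
q=s_{j+2}=N^2+N+1,\qquad a=\frac{N^2}q,\qquad b=\frac1{N+1},\qquad c=\frac N{(N+1)q}.
\]
Then $a+b+c=1$ and $N_{j+2}=N(N+1)q$, so $ab=N^3/N_{j+2}$. By \eqref{eq:lower},
\begin{equation}\label{eq:ab}
V_1(K)\,a\ge1,\qquad\text{and}\qquad V_2(K)\,ab\ge1\ \text{ if }n\ge3.
\end{equation}

\subsection{Fibers of dimension two and three}

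\begin{proposition}\label{low}
If $j\ge2$ and $n\in\{2,3\}$, then \eqref{eq:goal} holds.
\end{proposition}

\begin{proof}
We have $N\ge6$. For $n=2$, apply \eqref{eq:planar} with $v=q/N^2$. Since $1+1/N<v<3/2$, it gives $\Vol(K)/r<(N+1)^2/N=u$.

For $n=3$, we have $u=(N+1)^2q^2/N^2$. Thus $1/(abc)=u/N$ and $u>(N+1)^4$. If $V_2(K)\le1/(ac)$, use \eqref{eq:chord} with $y=(a,b)$, which is admissible by \eqref{eq:ab}. Here $\tau=c$ and $b<a$, so $\Vol(K)/r\le3u/N<u$. Otherwise $y=(a,c)$ is admissible, with $\tau=b$. Then \eqref{eq:section} with $i=0$ gives
\[
\Vol(K)/r\le\max\{6(N+1)^3,\ 3u/N\}<u.\qedhere
\]
\end{proof}

\subsection{Fibers of dimension at least four}

\begin{proposition}\label{high}
If $n\ge4$ and $d\ge6$, then \eqref{eq:goal} holds.
\end{proposition}

\begin{proof}
Take
\[
y=\Bigl(a,b,\frac N{s_{j+3}},\ldots,\frac N{s_{d-1}}\Bigr)\ \text{ if }j\ge1,\qquad
y=\Bigl(\frac13,\frac37,\frac16,\frac1{s_4},\ldots,\frac1{s_{d-1}}\Bigr)\ \text{ if }j=0.
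\]
In both cases $y_1\cdots y_i=N^{i+1}/N_{j+i}$ for $3\le i<n$, and so $Y=N_{d-1}/N^n$. The product conditions follow from \eqref{eq:lower} and \eqref{eq:ab}. By \eqref{eq:sylvester},
\[
\tau>c-\frac N{N_{j+2}}=\frac{N-1}{(N+1)q}\ \text{ if }j\ge1,\qquad
\tau>1-\frac13-\frac37-\frac16-\frac1{42}=\frac1{21}\ \text{ if }j=0.
\]
Thus $y$ is admissible and $1/\tau<t$, where $t=21$ for $j\le1$ and $t=7q/5$ for $j\ge2$.

We claim that
\begin{equation}\label{eq:growth}
n!\,t^n<u.
\end{equation}
Fix $j$ and use induction on $n$. For $(j,n)=(0,6)$ and $(1,5)$, the left side is below $10^{11}$ and the right side is above $10^{11}$. For $j\ge2$ and $n=4$, the inequality $N_{j+3}>N_{j+2}^2$ gives
\[
u>\frac{(N+1)^4}Nq^4>343q^4>24t^4.
\]
Passing from $n$ to $n+1$ multiplies the left side by $(n+1)t$ and the right side by $s_d^2/N$, where $d=j+n$. Since $s_d>n+1$ and $s_d>tN$, the claim follows.

From \eqref{eq:growth} and $n\ge4$ we get $N_{d-1}^2>n!\,t^nN^{n+1}\ge(ntN)^2$, and hence $ntY<u$. So both terms in \eqref{eq:section} with $i=0$ are smaller than $u$.
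\end{proof}

\subsection{Proof of the main theorem}

Among the pairs with $n\ge2$ and $j+n\ge4$, Propositions~\ref{low} and~\ref{high} omit only
\begin{equation}\label{eq:remaining}
(j,n)\in\{(1,3),\ (0,4),\ (1,4),\ (0,5)\}.
\end{equation}
Proposition~\ref{small} establishes \eqref{eq:goal} for these.

\begin{proof}[Proof of Theorem~\ref{main}]
Define $j$ and $n$ by \eqref{eq:setup}. If $n\ge2$, then Proposition~\ref{reduction} and \eqref{eq:goal} give
\[
\Vol(P)\le N^{n+1}\Vol(K)<(k+1)N_{d-1}^2.
\]
If $n=1$, then Theorem~\ref{equality} gives the bound and shows that equality implies $P\simeq S_{d,k}$. Conversely, $S_{d,k}$ attains the bound.
\end{proof}

\appendix

\section{Proof of the sharp covering inequality}\label{app:covering}

We construct a divisor on the torus $\T=(\mathbb C^*)^n$ that has a small Newton polytope and has a point as a log canonical center. Cutting centers down to a point and applying a vanishing theorem is the method of Angehrn and Siu \cite{AS}, Helmke \cite{Hel}, and Kawamata \cite{Kaw}. For recent work on Fujita's conjecture, whose results we do not use, see \cite{Han,OAIF}. Divisors formed from bases of a linear system come from Fujita and Odaka \cite{FO} and Blum and Jonsson \cite{BJ}, and bases adapted to two filtrations are used as by Abban and Zhuang \cite{AZ}. Orders of vanishing at a point of the torus have been applied to lattice problems by Ambro and Ito \cite{AI} and in OpenAI's proof of Ehrhart's volume conjecture (see \cite[Section~1]{LTTZ} for the reference).

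We work with all bases at once. This makes the construction translation invariant, so that the minimal centers are cosets of subtori and correspond to lattice projections.

\subsection{Log canonical centers}

By a \emph{valuation} we mean $v=\gamma\ord_E$, where $\gamma\in\Q_{>0}$ and $E$ is a prime divisor on a smooth variety $U$ with a projective birational morphism $g:U\to\T$. Its \emph{center} is $g(E)$, and its \emph{log discrepancy} is $A(v)=\gamma(1+\ord_EK_{U/\T})$. For an effective $\Q$-divisor $D$ on $\T$, put $A_D(v)=A(v)-v(D)$. We write $A(E)$ and $A_D(E)$ when $v=\ord_E$. The divisor $D$ is \emph{log canonical} (lc) if $A_D\ge0$. In that case a valuation with $A_D(v)=0$ is an \emph{lc place} of $D$, and its center is an \emph{lc center}. We use three standard theorems.

\begin{enumerate}[label=\textup{(F\arabic*)}]
\item If $D$ is lc, every irreducible component of the intersection of two lc centers is an lc center \cite[Proposition~1.5]{Kaw}.
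\item If $D$ is effective and $g:U\to\T$ is a log resolution of $D$, the union of the prime divisors $E\subset U$ with $A_D(E)\le0$ has connected intersection with every fiber of $g$ \cite[Theorem~5.48]{KM}.
\item Let $X$ be smooth and projective, $L$ an integral divisor, and $D$ an effective $\Q$-divisor with $L-D$ nef and big. Then $H^1(X,\mathcal O_X(K_X+L)\otimes\mathcal J(D))=0$ \cite[Theorem~9.4.8]{Laz}. The zero set of the multiplier ideal $\mathcal J(D)$ is the union of the centers of the valuations over $X$ with $A_D(v)\le0$.
\end{enumerate}

For a nonzero Laurent polynomial $f$, let $\dv f$ be its divisor on $\T$ and $\Newt f$ its Newton polytope.

\begin{lemma}\label{nadel}
Let $D=\sum_lc_l\dv f_l$, with $c_l\in\Q_{\ge0}$, be lc and have a point as an lc center. Then the Minkowski sum $\Pi=\sum_lc_l\Newt f_l$ satisfies $\Pi+\Z^n=\R^n$.
\end{lemma}

\begin{proof}
Let $v$ be an lc place centered at a point $z$. Let $G$ be the divisor of a general linear combination of the functions $x_i-z_i$; its Newton polytope is $\Delta=\conv(0,e_1,\ldots,e_n)$. Given a rational $0<\varepsilon<1$, choose a rational $0<\eta<\varepsilon$ with $\eta A(v)\le\varepsilon v(G)$. Put $D'=(1-\eta)D+\varepsilon G$. Then $A_{D'}(v)\le0$. On the other hand, $(1-\eta)D$ has positive log discrepancies, and $G$ moves in a linear system that is free outside $z$. By Bertini's theorem, the zero set of $\mathcal J(D')$ in $\T$ is exactly $\{z\}$.

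Fix $\xi\in\Q^n$ and put $\Pi'=\xi+(1-\eta)\Pi+2\varepsilon\Delta$. Let $X$ be a smooth projective toric variety whose fan refines the normal fan of $\Pi'$, and hence that of $\Delta$. Denote its primitive ray generators by $u_\rho$ and its boundary divisors by $X_\rho$. For a rational polytope $C$, put
\[
m_\rho(C)=\min_{p\in C}\langle u_\rho,p\rangle,\qquad L_C=-\sum_\rho m_\rho(C)X_\rho.
\]
The closure of $\dv f$ in $X$ is linearly equivalent to $L_{\Newt f}$. Set $L=\lceil L_{\Pi'}\rceil$ and $D''=\overline{D'}+L-L_{\Pi'}$. Then $D''$ is effective, and $L-D''\sim_\Q\varepsilon L_\Delta$ is nef and big. Since $z$ is an isolated zero of $\mathcal J(D'')$, (F3) gives $H^0(X,K_X+L)\ne0$.

As $K_X=-\sum_\rho X_\rho$, this space is spanned by the monomials $x^p$ with $\langle u_\rho,p\rangle\ge\lfloor m_\rho(\Pi')\rfloor+1$ for all $\rho$. Thus $\Pi'$ contains a lattice point. Letting $\varepsilon\to0$, we see that $\xi+\Pi$ contains one. The closed set $\Pi+\Z^n$ therefore contains $\Q^n$.
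\end{proof}

The next lemma is a form of inversion of adjunction; compare \cite{Hac}. We include a proof from (F2).

\begin{lemma}\label{lifts}
Let $D$ be lc, and let $Z$ be an lc center of $D$ that contains no other lc center. Let $B=\sum_lc_l\dv f_l$ and $B'=\sum_lc_l\dv f'_l$, where $c_l\in\Q_{\ge0}$ and the Laurent polynomials satisfy $f_l|_Z=f'_l|_Z\ne0$. If $D+B$ is lc, then $A_{D+B'}(v)\ge0$ for every valuation $v$ whose center meets $Z$.
\end{lemma}

\begin{proof}
Suppose that the conclusion fails for $v=\ord_{E_0}$. Choose a rational $0<s<1$ with $A_{D+sB'}(E_0)<0$. Take a log resolution $g:U\to\T$ of $D$, of all $f_l$ and $f'_l$, and of the ideal of $Z$. We arrange that $E_0$ and an lc place of $D$ with center $Z$ appear on $U$. Let $G$ be the divisor of a general linear combination of generators of the ideal of $Z$. By Bertini's theorem, the pullbacks of all these divisors and the exceptional divisors together have simple normal crossings.

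If $E\subset U$ is an lc place of $D$, then $\ord_EG>0$ exactly when $g(E)\subseteq Z$, that is, when $g(E)=Z$. Let $\delta$ be the minimum of $A(E)/\ord_EG$ over the lc places on $U$ with center $Z$, and put $D_\varepsilon=(1-\varepsilon)D+\varepsilon\delta G$. Every lc place $E\subset U$ of $D$ has $\ord_EB=0$, and therefore
\[
A_{D_\varepsilon+sB}(E)=\varepsilon\bigl(A(E)-\delta\ord_EG\bigr)\ge0.
\]
Every other prime divisor $E\subset U$ has $A_{D+sB}(E)\ge(1-s)A_D(E)>0$. Only finitely many divisors are affected by the perturbation. So for small rational $\varepsilon>0$, we still have $A_{D_\varepsilon+sB'}(E_0)<0$, while
\[
\mathcal E=\{E\subset U:A_{D_\varepsilon+sB}(E)\le0\}
\]
is nonempty and consists of divisors with center $Z$ and $A_{D_\varepsilon+sB}(E)=0$.

Define $\mathcal E'$ in the same way using $B'$. For $E\in\mathcal E$ we have $\ord_EB=\ord_EB'=0$. Hence $\mathcal E\subseteq\mathcal E'$ and $E_0\in\mathcal E'\setminus\mathcal E$. Apply (F2) to $D_\varepsilon+sB'$ over a point of $Z\cap g(E_0)$. It shows that some $E\in\mathcal E$ meets some $F\in\mathcal E'\setminus\mathcal E$. The pullbacks of $f_l$ and $f'_l$ restrict to the same nonzero function on $E$. Because the crossings are normal, the order of this function along a component of $E\cap F$ equals both $\ord_Ff_l$ and $\ord_Ff'_l$. Thus $\ord_FB=\ord_FB'$, which puts $F$ in $\mathcal E$, a contradiction.
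\end{proof}

\subsection{Systems of monomials}

For a finite set $M\subset\Z^n$, let $W_M$ be the span of the monomials $x^p$ with $p\in M$. A valuation $v$ filters $W_M$ by the subspaces $\{f:v(f)\ge\lambda\}$. A basis is \emph{adapted} to a filtration if every subspace of the filtration is spanned by a subset of the basis. We use two facts of linear algebra: bases adapted to $v$ maximize the sum of the values $v(f)$, and any two filtrations have a common adapted basis.

A \emph{system} $\mathcal S$ is a finite list of pairs $(M_a,c_a)$, with $M_a\subset\Z^n$ finite and $c_a\in\Q_{\ge0}$. Its \emph{basis divisors} are the divisors
\[
\sum_ac_a\sum_{f\in\mathcal B_a}\dv f,
\]
where each $\mathcal B_a$ is a basis of $W_{M_a}$. We call $\mathcal S$ \emph{lc} if all its basis divisors are lc. A \emph{place} of an lc system is an lc place of one of its basis divisors. By maximality, a place $v$ is then an lc place of every basis divisor whose bases are adapted to $v$. The \emph{centers} of $\mathcal S$ are the centers of its places, together with $\T$ itself.

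Translation by an element of $\T$ preserves every $W_M$. It therefore permutes the basis divisors and the centers.

\begin{lemma}\label{core}
Every lc system has a center $H$ that is a subtorus of $\T$, such that every center is a union of cosets of $H$.
\end{lemma}

\begin{proof}
Given two places, choose bases adapted to both. They become lc places of the same basis divisor. By (F1), the components of an intersection of two centers are again centers.

Let $H$ be a center of least dimension, translated so that $1\in H$. Let $Z$ be a center and $z\in Z$. A component of $H\cap z^{-1}Z$ through $1$ is a center, so it equals $H$. Thus $zH\subseteq Z$. For $Z=H$, irreducibility gives $zH=H$ for all $z\in H$. Hence $H$ is a closed irreducible subgroup of $\T$, that is, a subtorus.
\end{proof}

We call $H$ the \emph{core} of the system. The empty system has core $\T$.

\begin{lemma}\label{cut}
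Let $\mathcal S$ be an lc system with core $H$. Let $M\subset\Z^n$ be finite, with $|M|\ge2$, and suppose that the monomials $x^p$, $p\in M$, restrict to distinct characters of $H$. Then there is $c\in\Q_{\ge0}$ such that appending $(M,c)$ to $\mathcal S$ gives an lc system with core $H'\subsetneq H$.
\end{lemma}

\begin{proof}
For basis divisors $D$ of $\mathcal S$ and $B$ of $(M,1)$, put
\[
c(D,B)=\sup\{t\ge0:D+tB\text{ is lc}\}.
\]
If $B\ne0$, this is the minimum of $A_D(E)/\ord_EB$ over the divisors $E$ with $\ord_EB>0$ on a log resolution. The choices of bases are parametrized by a variety. By generic smoothness and Noetherian induction, that variety has a finite stratification with a simultaneous log resolution over each stratum. Hence $c(D,B)$ takes finitely many values. Let $c$ be the least one. It is finite, because $|M|\ge2$ allows $B\ne0$.

The enlarged system is lc. It still has $H$ as a center, since the monomial basis gives $B=0$. So its core $H'$ lies in $H$. For a pair with $c(D,B)=c$, the divisor $D+cB$ has an lc place $v$ with $v(B)>0$. The center of $v$ lies in the zero set of a nonzero $f\in W_M$. By linear independence of characters, $f$ does not vanish identically on any coset of $H$. This center is therefore not a union of cosets of $H$, and $H'\ne H$.
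\end{proof}

\subsection{Bounding the Newton polytope}

\begin{proof}[Proof of Theorem~\ref{covering}]
We may assume that $0\in\Int(K)$ and, after increasing the $y_i$ slightly, that they are rational. Write $\|p\|=\min\{t\ge0:p\in tK\}$, and fix $\varepsilon>0$.

\smallskip
\emph{Step 1: choice of exponents.}
For $1\le i\le n$, let $\lambda^{(i)}_1\le\lambda^{(i)}_2\le\cdots$ list the numbers $y_1\alpha_1+\cdots+y_i\alpha_i$, $\alpha\in\Z_{\ge0}^i$, with multiplicity. We claim that every lattice projection $\varphi$ of rank $i$ is injective on some finite set $M\subset\Z^n$ with $|M|\ge2$ and
\begin{equation}\label{eq:cost}
\sum_{p\in M}\|p\|\le(1+\varepsilon)\sum_{l=1}^{|M|}\lambda^{(i)}_l.
\end{equation}
Order the points of $\Z^i$ by their gauge with respect to $\varphi K$, and let $\gamma_1\le\gamma_2\le\cdots$ be the values. As $t\to\infty$,
\[
|\{l:\gamma_l\le t\}|\sim\frac{\Vol(\varphi K)}{i!}\,t^i,\qquad
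|\{l:\lambda^{(i)}_l\le t\}|\sim\frac{t^i}{i!\,y_1\cdots y_i}.
\]
The hypothesis thus gives $\gamma_l\le(1+o(1))\lambda^{(i)}_l$. The integer preimages of a point of $\Z^i$ form a coset of a lattice that spans $\ker\varphi$. So the $l$th point has an integer preimage $p_l$ with $\|p_l\|\le\gamma_l+O(1)$. Since $\lambda^{(i)}_l\to\infty$, any sufficiently long initial segment of $p_1,p_2,\ldots$ satisfies \eqref{eq:cost}.

\smallskip
\emph{Step 2: cutting the core to a point.}
Let $\mathcal S_0$ be the empty system. Suppose that $\mathcal S_a$ is lc, with core $H_a$ of dimension $i_a>0$. Restriction of characters to $H_a$ is a lattice projection of rank $i_a$. Choose $M_a$ for it by Step~1, and append $(M_a,c_a)$ by Lemma~\ref{cut} to obtain $\mathcal S_{a+1}$. After $m\le n$ steps we have
\[
\T=H_0\supsetneq H_1\supsetneq\cdots\supsetneq H_m=\{1\}.
\]

Let $v$ be a place of $\mathcal S_m$ centered at $1$. Choose a basis of each $W_{M_a}$ adapted both to $v$ and to the filtration by the subspaces $W_{M_a\cap tK}$, $t\ge0$. Its elements can be labeled $f_p$, $p\in M_a$, so that $\Newt f_p\subseteq\|p\|K$. The resulting basis divisor is lc and has $\{1\}$ as an lc center. Lemma~\ref{nadel} and \eqref{eq:cost} give
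\begin{equation}\label{eq:mu}
\mu(K)\le\sum_{a<m}c_a\sum_{p\in M_a}\|p\|\le(1+\varepsilon)\sum_{a<m}c_a\sum_{l=1}^{|M_a|}\lambda^{(i_a)}_l.
\end{equation}
It remains to bound the last double sum by $y_1+\cdots+y_n$.

\smallskip
\emph{Step 3: truncating the exponents.}
The characters trivial on the $H_a$ form a chain of saturated sublattices. After a change of lattice basis, we may therefore assume that
\[
H_a=\{x_{i_a+1}=\cdots=x_n=1\}\qquad(0\le a\le m).
\]
For $p\in M_a$, let $p^0$ be obtained by setting its last $n-i_a$ coordinates to zero. Then $p\mapsto p^0$ is a bijection onto a set $M_a^0$, and $x^p=x^{p^0}$ on $H_a$. Let $\mathcal S'_a$ consist of $\mathcal S_a$ followed by the pairs $(M_b^0,c_b)$, $a\le b<m$. We show by descending induction that $\mathcal S'_a$ is lc for $1\le a\le m$. This holds for $\mathcal S'_m=\mathcal S_m$.

Suppose that $\mathcal S'_{a+1}$ is lc and $\mathcal S'_a$ is not, where $1\le a<m$. Then some basis divisor of $\mathcal S'_a$ has negative log discrepancy at a valuation $v$. By translation, we may assume that the center of $v$ contains $1$. Let $w$ be a place of $\mathcal S_a$ with center $H_a$. Choose new bases, all adapted to $v$, with those belonging to $\mathcal S_a$ also adapted to $w$. Write the resulting divisor as $D+B'$, where $D$ is the part belonging to $\mathcal S_a$. We still have $A_{D+B'}(v)<0$. Moreover, $H_a$ is an lc center of $D$, and by Lemma~\ref{core} it contains no other.

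In the chosen basis of $W_{M_a^0}$, replace each monomial $x^{p^0}$ by $x^p$. This turns $B'$ into a divisor $B$ such that $D+B$ is a basis divisor of $\mathcal S'_{a+1}$, and hence is lc. The replacement does not change any restriction to $H_a$. These restrictions are nonzero, because the polynomials defining $B'$ involve only $x_1,\ldots,x_{i_a}$. Lemma~\ref{lifts} now gives $A_{D+B'}(v)\ge0$, a contradiction.

Since $M_0^0=M_0$, we conclude that the system $\mathcal S'_1=((M_a^0,c_a))_{a<m}$ is lc.

\smallskip
\emph{Step 4: testing with one valuation.}
Let $v_y$ be the order of vanishing at $1$ in which $x_i-1$ has weight $y_i$. It is a rational multiple of the valuation of a weighted blow-up, and $A(v_y)=y_1+\cdots+y_n$. The elements of $W_{M_a^0}$ depend only on $x_1,\ldots,x_{i_a}$. So the condition $v_y(f)\ge\lambda^{(i_a)}_l$ asks at most $l-1$ of their Taylor coefficients to vanish. Consequently, the $l$th smallest value of $v_y$ on an adapted basis is at least $\lambda^{(i_a)}_l$. The basis divisor $D$ of $\mathcal S'_1$ formed from such bases is lc, so
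\[
\sum_{a<m}c_a\sum_{l=1}^{|M_a|}\lambda^{(i_a)}_l\le v_y(D)\le A(v_y)=y_1+\cdots+y_n.
\]
Substitute this in \eqref{eq:mu} and let $\varepsilon\to0$.
\end{proof}

\section{Remaining cases in dimensions four and five}\label{app:small}

We keep the notation of Section~\ref{sec:strict} and abbreviate $V_i=V_i(K)$. A large value of $V_i$ permits a smaller vector $y$, while a small value improves the first term in Proposition~\ref{count}. We divide into cases accordingly.

\begin{proposition}\label{small}
Inequality \eqref{eq:goal} holds for the four pairs in \eqref{eq:remaining}.
\end{proposition}

\begin{proof}
If $j=0$, the $V_i$ are integers, and \eqref{eq:lower} gives $V_1\ge3$, $V_2\ge7$, $V_3\ge43$, and, for $n=5$, $V_4\ge1807$.

If $j=1$, it gives $V_1\ge7/4$, $V_2\ge43/8$, and, for $n=4$, $V_3\ge1807/16$. Here $Q$ is a segment of length two with midpoint $p$. Every vertex of $K$ comes from a vertex of $P$ or the midpoint of an edge, so $2V_1\in\Z$. Hence $V_1=2$ or $V_1\ge5/2$.

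In each row of the following table, these lower bounds and the stated assumptions make $y$ admissible. The last column is an upper bound for the right side of the indicated inequality.

\begin{center}
\small
\renewcommand{\arraystretch}{1.35}
\begin{tabular}{lllrlr}
\toprule
Assumptions & $y$ & $\tau$ & $Y$ & Inequality & Bound\\
\midrule
\multicolumn{6}{l}{$(j,n)=(1,3)$, \ $u=110.25$}\\
$V_2\le14$ & $(\frac12,\frac25)$ & $\frac1{10}$ & $5$ & \eqref{eq:chord} & $105$\\
$V_2\ge14$, $V_1=2$ & $(\frac12,\frac17)$ & $\frac5{14}$ & $14$ & \eqref{eq:section}, $i=1$ & $95$\\
$V_2\ge14$, $V_1\ge\frac52$ & $(\frac25,\frac15)$ & $\frac25$ & $\frac{25}2$ & \eqref{eq:section}, $i=0$ & $94$\\
\midrule
\multicolumn{6}{l}{$(j,n)=(0,4)$, \ $u=1764$}\\
$V_3\le96$ & $(\frac38,\frac8{21},\frac29)$ & $\frac{11}{504}$ & $\frac{63}2$ & \eqref{eq:chord} & $1728$\\
$V_3\le132$, $V_2\ge9$ & $(\frac13,\frac13,\frac3{10})$ & $\frac1{30}$ & $30$ & \eqref{eq:chord} & $1760$\\
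$V_3\ge132$, $9\le V_2\le10$ & $(\frac13,\frac13,\frac3{44})$ & $\frac{35}{132}$ & $132$ & \eqref{eq:section}, $i=2$ & $1707$\\
$V_3\ge132$, $11\le V_2\le14$ & $(\frac13,\frac3{11},\frac1{12})$ & $\frac{41}{132}$ & $132$ & \eqref{eq:section}, $i=2$ & $1742$\\
$V_3\ge132$, $V_2\ge15$ & $(\frac13,\frac15,\frac5{44})$ & $\frac{233}{660}$ & $132$ & \eqref{eq:section}, $i=0$ & $1546$\\
\midrule
\multicolumn{6}{l}{$(j,n)=(1,4)$, \ $u=101926.125$}\\
$V_2\le14$ & $(\frac12,\frac38,\frac1{20})$ & $\frac3{40}$ & $\frac{320}3$ & \eqref{eq:section}, $i=2$ & $29867$\\
$V_2\ge14$ & $(\frac12,\frac17,\frac17)$ & $\frac3{14}$ & $98$ & \eqref{eq:section}, $i=0$ & $11383$\\
\midrule
\multicolumn{6}{l}{$(j,n)=(0,5)$, \ $u=3261636$}\\
$V_3\le126$ & $(\frac13,\frac37,\frac16,\frac1{42})$ & $\frac1{21}$ & $1764$ & \eqref{eq:section}, $i=3$ & $1111320$\\
$V_3\ge126$, $V_2\le8$ & $(\frac13,\frac37,\frac1{16},\frac1{16})$ & $\frac{19}{168}$ & $1792$ & \eqref{eq:section}, $i=2$ & $331825$\\
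$V_3\ge126$, $V_2\ge9$ & $(\frac13,\frac13,\frac1{14},\frac1{14})$ & $\frac4{21}$ & $1764$ & \eqref{eq:section}, $i=0$ & $478606$\\
\bottomrule
\end{tabular}
\end{center}

Every bound is less than $u$. The only case not listed is $(j,n)=(0,4)$ with $V_2\le8$ and $V_3>96$.

In that case $K=P$. Choose coordinates in which the image $R$ of $P\subset\R^2\times\R^2$ in the first factor has $\Vol(R)\le8$. The lattice width of $R$ is at least $3$. A lattice polygon of width at least $3$ with at most one interior lattice point is equivalent to $\conv(0,3e_1,3e_2)$ \cite[Theorem~1.1]{ACFH}, which has normalized volume $9$. So $R$ has at least two interior lattice points. For one of them, say $p$,
\[
I(P_p)+1\le\lfloor k/2\rfloor+1\le\tfrac23r.
\]
For any lattice projection $\varphi:\R^2\to\R$, Lemma~\ref{fiber} applied to $(\mathrm{id}\times\varphi)P$ gives $96<8^2\vol(\varphi P_p)$. Thus $V_1(P_p)\ge3/2$. By Lemma~\ref{fiber} and \eqref{eq:planar},
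\[
\Vol(P)\le8^3\cdot\frac92\cdot\frac23\,r=1536r<1764r.\qedhere
\]
\end{proof}

\end{document}
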